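\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\al}{\alpha}
\newcommand{\pa}{\partial}
\newcommand{\vp}{\varphi}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\sx}{\langle\xi\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

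\begin{document}

\title{Splash singularities from small perturbations of a circular cavity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In this paper, we show that arbitrarily small perturbations of a circular cavity in a 2D ideal fluid with surface tension can develop a splash singularity before the cavity closes. For a fluid annulus, the flow has finite energy and the perturbation is small in $C^s$ for any given $s<7/2$. For a bubble at rest in the whole plane, $s$ is arbitrary and the velocity decays like the inverse of the distance.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Statement of the Problem}

In this paper, we show that a splash can grow out of arbitrarily small ripples on the wall of a circular cavity.

An ideal fluid occupies a region $\Omega(t)$ of the complex $Z$-plane, with vacuum in the complement. Its velocity is $v=\nabla\phi$, where
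\begin{equation}\label{euler}
\Delta\phi=0,\qquad \phi_t+\tfrac12|\nabla\phi|^2+p=0\qquad\text{in }\Omega(t).
\end{equation}
We normalize the surface tension to one, so that the boundary conditions are
\begin{equation}\label{bc}
\pa\Omega(t)\text{ moves with the fluid},\qquad p=\text{curvature of }\pa\Omega(t)\quad\text{on }\pa\Omega(t).
\end{equation}
The curvature is positive where the fluid is convex. There is no gravity. We consider two settings:
\begin{itemize}
\item Annular: $\Omega(t)$ is the region between an inner Jordan curve $\Gamma(t)$ and an outer one $\tilde\Gamma(t)$.
\item Exterior: $\Omega(t)$ is the outside of a Jordan curve $\Gamma(t)$, and $\phi-q\log|Z|$ is bounded for a constant $q$. (The constancy of $q$ means that the pressure is bounded.)
\end{itemize}
We call the inside of $\Gamma(t)$ the cavity.

In both settings there are radial solutions, with $\Gamma=\{|Z|=R(t)\}$, $v=q\nabla\log|Z|$ and $q=RR_t$. In the annular setting $\tilde\Gamma=\{|Z|=\tilde R(t)\}$, and $\tilde R^2-R^2$ and $\frac12q^2\log(\tilde R/R)+R+\tilde R$ are conserved. If $q<0$ initially, or if an annulus is released from rest, the cavity shrinks to a point in finite time. This is the planar form of Rayleigh's collapse \cite{Ray}. We ask whether an arbitrarily small asymmetry can make the wall of the cavity run into itself before the collapse is complete.

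We recall what is known about this question. The linear instability of spherical collapse goes back to Birkhoff \cite{Bir} and Plesset--Mitchell \cite{PM}. For the planar collapse, which models the neck of a disconnecting bubble, Schmidt et al.\ \cite{SKZN} found that azimuthal vibrations persist while the radius decreases. Turitsyn--Lai--Zhang \cite{TLZ} simulated the exterior problem without surface tension, and concluded that slight asymmetries replace the implosion by a smooth self-contact at finite speed. See Enr\'iquez et al.\ \cite{Enr} for experiments. We know of no proof of such a statement, with or without surface tension.

A smooth self-contact of the interface is called a splash. That splashes occur was proved by Castro et al.\ in \cite{CCFGG}, and with surface tension in \cite{CCFGG2}. Coutand--Shkoller \cite{CS2} treated three dimensions. These authors solve the equations for a short time backward from a self-touching state, so the initial interface is already close to touching itself. C\'ordoba--Enciso--Grubic \cite{CEG} constructed stationary splashes.

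For small data near a flat surface, the known results on capillary waves go in the other direction: Ionescu--Pusateri \cite{IP} and Ifrim--Tataru \cite{IT} proved global regularity for localized data, and Berti--Delort \cite{BD} proved almost global regularity for periodic gravity-capillary waves.

Other singularities have been found recently. Luo--Yang \cite{LY1}, \cite{LY2} constructed axisymmetric flows in which a tubular cavity collapses onto a circle, and Carballeira et al.\ \cite{Car} constructed self-similar capillary waves whose curvature blows up at a point.

The scenario behind our proof is the following. Place on $\Gamma$ a small traveling ripple with $m\gg1$ wavelengths. It oscillates much faster than the cavity shrinks, and surface tension dominates the acceleration of the wall as long as $m^2R\gg q^2$. The ripple should then remain close to one of Crapper's exact capillary waves \cite{Cr1}, with a slope that grows like $R^{-5/4}$ while it is small. The steepest embedded Crapper waves are about to touch themselves, so the process should end in a splash. The idea that slow compression drives ripples along this family appears in formal and numerical work of Crapper \cite{Cr2} and Dyachenko--Newell \cite{DN}. We prove that exact solutions of (\ref{euler}--\ref{bc}) follow it from a nearly circular wall up to the moment of contact.

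\subsection{Crapper Waves}

Let $\zeta=e^{-i\al}$, $\Im\al\le0$. The Crapper wave of amplitude $A\in[0,1)$ is the curve $z_A(\al)$, $\al\in\R$, with the fluid below it, moving with speed $c_A>0$, where
\begin{equation}\label{crapper}
z_A(\al)=\al-\frac{4iA\zeta}{1+A\zeta}+i\,\mathrm{const},\qquad
\pa_\al z_A=\Big(\frac{1-A\zeta}{1+A\zeta}\Big)^2,\qquad c_A^2=\frac{1-A^2}{1+A^2}.
\end{equation}
The real constant makes the mean height zero. The momentum per period is
\begin{equation}\label{mom}
P(A)=16\pi A^2(1-A^2)^{-3/2}(1+A^2)^{-1/2}.
\end{equation}
There is an amplitude $A_*<1/2$ such that the curve is embedded for $A<A_*$ and touches itself once per period for $A=A_*$. (See Lemma \ref{geom}.)

\subsection{Main Results}

\begin{defi}
A smooth solution of (\ref{euler}--\ref{bc}) on $[0,T)$ \emph{ends in a splash} at time $T<\infty$ if
\begin{enumerate}
\item $\pa\Omega(t)$ is embedded for $t<T$;
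\item each boundary component has a parametrization $X(\al,t)$ such that $X$ and $v(X,t)$ are $C^\infty$ up to $t=T$, with $X_\al\ne0$;
\item $X(\cdot,T)$ has a multiple point.
\end{enumerate}
The splash is \emph{nondegenerate} if at each multiple point exactly two arcs meet, the gap between them vanishes exactly to second order, and their relative normal velocity is not zero.
\end{defi}

Fix radii $0<R_0<\tilde R_0$ and a number $q_0$, and consider the radial state with these radii and velocity $q_0\nabla\log|Z|$. By an \emph{$\varepsilon$-perturbation of order $s$} of this state we mean smooth initial data
\[
\Gamma=\{(R_0+\eta(\varpi))e^{i\varpi}:\varpi\in\T\},\qquad \tilde\Gamma=\{|Z|=\tilde R_0\},\qquad \phi=q_1\log|Z|+\phi_1,
\]
where $\T=\R/2\pi\mathbb{Z}$, such that
\[
\|\eta\|_{C^s(\T)}+|q_1-q_0|+\|\nabla\phi_1\|_{C^{s-3/2}(\overline\Omega)}+\|\nabla\phi_1\|_{L^2(\Omega)}<\varepsilon .
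\]
In the exterior setting, here and below, everything that refers to $\tilde\Gamma$ is to be omitted.

\begin{theorem}[Splash near a collapsing cavity]\label{main1}
In either setting, let $q_0\le0$, $3/2<s<7/2$ and $\varepsilon>0$. There is a smooth solution of (\ref{euler}--\ref{bc}) that starts from an $\varepsilon$-perturbation of order $s$ of the radial state and ends in a nondegenerate splash. At that time the cavity still has positive area.
\end{theorem}

In particular, the theorem applies to any fixed annulus at rest. In the exterior setting the state of rest is an equilibrium, and near it we can remove the restriction on $s$.

\begin{theorem}[Splash near a bubble at rest]\label{main2}
In the exterior setting with $q_0=0$, the conclusion of Theorem \ref{main1} holds for every $s>3/2$.
\end{theorem}

The perturbations in Theorem \ref{main2} have a small flux $q_1<0$. Their velocity is small in $L^r$ for any given $r>2$, but it is not in $L^2$. Both theorems follow from a more precise one.

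\begin{theorem}[Growth along the Crapper family]\label{main3}
Assume one of the following:
\begin{enumerate}
\item[(a)] the setting is annular or exterior, $1<\kappa<2$, and $q_1<0$ is fixed;
\item[(b)] the setting is exterior, $\kappa>1$, and $q_1=-m^{-\kappa/2}$.
\end{enumerate}
Let $s>3/2$. For every large integer $m$ there is a smooth solution, invariant under rotation by $2\pi/m$, with the following properties. Here $\pi R(t)^2$ is the area of the cavity.
\begin{enumerate}
\item It starts from a $Cm^{s-1-5\kappa/4}$-perturbation of order $s$ of the radial state with flux $q_1$.
\item It ends in a nondegenerate splash with exactly $m$ points of contact, all on $\Gamma$, at a time $T$ with $R(T)\asymp m^{-\kappa}$.
\item In the variables \eqref{change}, $\Gamma(t)$ is within $o(1)$ in $C^4$ of the Crapper wave of amplitude $A(t)$. The function $A(t)$ increases from $m^{-5\kappa/4}$ to $A_*+o(1)$, and $R^{5/2}P(A)$ is constant up to a factor $1+o(1)$. These limits are taken as $m\to\infty$, uniformly on $[0,T]$.
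\end{enumerate}
\end{theorem}

The solution goes through a number of oscillations that is a power of $m$, and it becomes large. The usual energy estimates lose a constant factor in each oscillation, so they are not enough. We construct an approximate solution whose error is smaller than any given power of $m$, a device used in instability problems by Grenier \cite{Gr}. We then prove two estimates that lose only a fixed power of $m$. The first controls the distance to the approximate solution in a low norm, by the energy--momentum method \cite{GSS}. The second controls the highest derivatives of the solution itself. Interpolation between them closes the argument. As in \cite{CCFGG}, we work in conformal charts in which the self-contact plays no role, so no estimate degenerates at the splash.

\subsection{Further Results}

Two extensions are immediate.
\begin{itemize}
\item[1.] (Any positive surface tension) Rescaling time gives Theorems \ref{main1} and \ref{main2} for every positive coefficient of surface tension, however small.
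\item[2.] (Cylinders) Flows independent of a third coordinate give the same statements for a hollow cylinder of fluid and for a cylindrical cavity in three dimensions.
\end{itemize}
We do not treat zero surface tension or the low modes simulated in \cite{TLZ}, and we do not claim that a splash is the generic outcome. The exponent $7/2$ comes from the condition $m^2R\gg q^2$; we do not know whether it can be improved.

\section{The equations in logarithmic coordinates}

We write $H$ for the periodic Hilbert transform, $|D|=H\pa_\al$, and $\Pi$ for the projection onto functions of mean zero. Integrals in $\al$ are over one period, and $\|\cdot\|_s$ is the norm of $H^s(\T)$ or of $H^s(\T)^2$. If $f$ is real, then $(H+i)f$ extends holomorphically to $\Im\al<0$, with a purely imaginary limit at $-i\infty$.

\subsection{The change of variables}

All our flows are invariant under rotation by $2\pi/m$. Let $\pi R^2$ and $\pi\tilde R^2$ be the areas enclosed by $\Gamma$ and $\tilde\Gamma$. We split
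\begin{equation}\label{split}
\phi=q(t)\log|Z|+\phi_0(t)+\phi_1+\tilde\phi_1,
\end{equation}
where $\phi_1$ is harmonic outside $\Gamma$ and vanishes at infinity, and $\tilde\phi_1$ is harmonic inside $\tilde\Gamma$ and vanishes at the origin. Then $RR_t=\tilde R\tilde R_t=q$. Put
\[
\mu=\frac1m,\qquad k=\frac mR,\qquad d\tau=k^{3/2}dt,\qquad \delta=-\frac{R_\tau}R,\qquad g=-\frac{R_{tt}}{k^2},
\]
and introduce $z=x+iy$ and $\psi$ by
\begin{equation}\label{change}
Z=Re^{i\mu(z+\vartheta(\tau))},\qquad \phi_1=k^{-1/2}\psi(z,\tau).
\end{equation}
The speed $c=\vartheta_\tau$ of the frame is at our disposal. The functions
\[
Y(y)=\frac{1-e^{-2\mu y}}{2\mu},\qquad W(y)=\frac{e^{2\mu y}-1-2\mu y}{2\mu^2}
\]
are smooth in $\mu$, also at $\mu=0$.

By the Riemann mapping theorem, the outside of $\Gamma$ corresponds to the image of $\{\Im\al<0\}$ under a map $z(\al)$ whose boundary values are $z=\al+(H+i)y$, with $y(\al)$ real and $2\pi$-periodic. The definition of $R$ says that
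\begin{equation}\label{area}
\int Y(y)x_\al\,d\al=0,
\end{equation}
which determines the mean of $y$ as a smooth function of $\Pi y$ and $\mu$. Our unknown is the pair of mean zero functions
\[
u=(\Pi y,\Psi),\qquad \Psi(\al,\tau)=\psi(z(\al,\tau),\tau).
\]

Suppose first that $\tilde\phi_1=0$. The kinematic condition states that $\Im(Z_t\overline{Z_\al})$ is the derivative of $\phi$ with respect to $\Im\al$. Since $-q\mu=k^{-1/2}\delta/\mu$, it reads
\[
e^{-2\mu y}\Big(\frac\delta\mu x_\al+\Im\big((z_\tau+c)\overline{z_\al}\big)\Big)=\frac\delta\mu x_\al+|D|\Psi .
\]
Equivalently, there is a real function $b(\al,\tau)$ such that
\begin{equation}\label{kin}
z_\tau+bz_\al=\bv,\qquad \bv=e^{2\mu y}(\psi_x+i\psi_y+2i\delta Y)-c .
\end{equation}

Next we transform Bernoulli's law. We have $R_t^2=k\delta^2/\mu^2$ and $\mu q_t=k(\delta^2/\mu-g)$, so
\[
q_t\log|Z|+\frac{q^2}{2|Z|^2}=q_t\log R+\tfrac12R_t^2+k(gy+\delta^2W).
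\]
A fixed point $Z$ has velocity $-c-i\delta/\mu$ in the $z$-plane. Hence
\[
\pa_t\phi_1=k\Big(\psi_\tau-c\psi_x-\frac\delta\mu\psi_y-\frac\delta2\psi\Big),\qquad
q\nabla\log|Z|\cdot\nabla\phi_1=k\,\frac\delta\mu\,e^{2\mu y}\psi_y .
\]
Define $B(\tau)$ by
\begin{equation}\label{defB}
\phi_0'+q_t\log R+\tfrac12R_t^2+kB=0 .
\end{equation}
Then $\hat p=p/k$ is given by
\begin{equation}\label{bern}
-\hat p=\psi_\tau-c\psi_x-\tfrac12\delta\psi+e^{2\mu y}\big(2\delta Y\psi_y+\tfrac12|\nabla\psi|^2\big)+gy+\delta^2W-B ,
\end{equation}
and on the interface
\begin{equation}\label{curv}
\hat p=K:=-\frac{\theta_\al+\mu x_\al}{J},\qquad \theta=\arg z_\al,\quad J=e^{-\mu y}|z_\al| .
\end{equation}
Here $J\,d\al$ and $K$ are the length element and the curvature in the flat metric $e^{-\mu y}|dz|$.

Equation \eqref{kin} gives $z_\tau=z_\al(H+i)\Im(\bv/z_\al)$. Equations (\ref{bern}--\ref{curv}) give the boundary values of $\psi_\tau$, and they give $B$ because these values have mean zero. Finally $\Psi_\tau=\psi_\tau+\nabla\psi\cdot z_\tau$. The system therefore takes the form
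\begin{equation}\label{model}
u_\tau=\cF(u;\mu,\delta,g)+cu_\al,\qquad B=\cB(u;\mu,\delta,g).
\end{equation}
These formulas only require $z_\al\ne0$ in the closed half-plane; the map $z$ need not be one-to-one. For $s\ge1$, the maps $\cF:H^{s+2}\to H^s$ and $\cB:H^3\to\R$ are smooth in $(u,\mu)$ and polynomial in $(\delta,g)$, and they respect translations in $\al$. They are affine in $g$. Since the mean of $y$ is quadratically small in $u$, we have
\begin{equation}\label{zero}
\cF(0)=0,\qquad \pa_g\cF=(0,-\Pi y),\qquad \cB(0)=-\mu,\qquad D\cB(0)=0 .
\end{equation}

The same computation applies to $\tilde\Gamma$ and $\tilde\phi_1$, with $-\mu$ in place of $\mu$ and with
\[
\tilde k=m/\tilde R,\qquad d\tilde\tau=\tilde k^{3/2}dt,\qquad \tilde\delta=-\tilde R_{\tilde\tau}/\tilde R,\qquad \tilde g=\tilde R_{tt}/\tilde k^2,\qquad\tilde\vartheta=0 .
\]
It defines $\tilde u$ and $\tilde B$. In the annular setting, $\tilde\phi_1$ adds error terms to \eqref{model}, and $\phi_1$ adds error terms to the analogous system for $\tilde u$. They are exponentially small in $m$; see Lemma \ref{radial}.

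\subsection{The equations for the radial motion}

Let
\[
\gamma=\frac{\delta^2}\mu=\frac{q^2}{m^2R},\qquad \rho=\frac R{\tilde R},\qquad \ell=\frac1{\log(\tilde R/R)},\qquad
\xi=(\mu,\delta,\gamma,\rho,\ell),\qquad\sx=|\mu|+|\delta|+|\gamma| ,
\]
with $\rho=\ell=0$ in the exterior setting. Differentiating these definitions, we find
\begin{equation}\label{xi}
\xi_\tau=V(g,\xi):=\big(0,\ \mu g-\tfrac12\delta^2,\ \delta(2g-\gamma),\ -\delta\rho(1-\rho^2),\ -\delta\ell^2(1-\rho^2)\big).
\end{equation}
Subtracting \eqref{defB} from its analogue for $\tilde\Gamma$ gives
\begin{equation}\label{qt}
q_t=\ell\big(\tfrac12(1-\rho^2)R_t^2+k(B-\rho\tilde B)\big),
\end{equation}
that is,
\begin{equation}\label{geq}
g=\gamma\big(1-\tfrac12\ell(1-\rho^2)\big)-\mu\ell(B-\rho\tilde B).
\end{equation}
Both formulas also hold in the exterior setting. In the annular setting, \eqref{qt} implies
\begin{equation}\label{radE}
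\frac d{dt}\Big(\frac{q^2}{2\ell}+R+\tilde R\Big)=mR_t\big((B+\mu)-\rho(\tilde B-\mu)\big).
\end{equation}

For small $\mu$, we denote by $G(u,\xi)$ the solution $g$ of the linear equation obtained from \eqref{geq} by putting $B=\cB(u;\mu,\delta,g)$ and $\tilde B=\mu$.

\subsection{The linearized equation}

We use the good unknowns of \cite{BHL}, \cite{Lan}. For a variation $\dot u$ of a smooth state $u$, let
\[
\cT(u)\dot u=w=(n,\vp),\qquad n=e^{-2\mu y}\Im(\dot z\,\overline{z_\al}),\qquad \vp=\dot\Psi-\nabla\psi\cdot\dot z .
\]
The function $n$ has mean zero by \eqref{area}. So does $\vp$, which is the trace of the variation of $\psi$ at fixed $z$. We recover $\dot z$ as $z_\al(H+i)(n/J^2)$. Thus $\cT(u)$ is an automorphism of the mean zero pairs in $H^s$ for each $s\ge0$. Note that $\cT(u)u_\al=(e^{-2\mu y}y_\al,\psi_x)$.

Let $\fa$ be minus the outer normal derivative of $\hat p$ in the metric $e^{-\mu y}|dz|$. We regard $\fa$ and $b$ as functions of $(u,\mu,\delta,g,c)$, computed from \eqref{model}. Define
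\[
\cL n=\big(\fa-K^2-(J^{-1}\pa_\al)^2\big)\frac nJ,\qquad
\cA w=\big(|D|\vp-(bn)_\al,\ -\Pi(b\vp_\al+\cL n)\big),\qquad \cD w=(2n,\tfrac12\vp).
\]
The operator $\cL$ is the sum of $-\pa_\al J^{-3}\pa_\al$ and a multiplication operator.

\begin{lemma}\label{lin}
Let $u_\tau=\cF(u)+cu_\al+f_1$ and $\dot u_\tau=(D\cF(u)+c\pa_\al)\dot u+f_2$, where $\delta,g,c$ are given functions of $\tau$. Then $w=\cT(u)\dot u$ satisfies
\begin{equation}\label{lineq}
w_\tau=(\cA+\delta\cD)w+D\cT(u)[f_1]\dot u+\cT(u)f_2 .
\end{equation}
\end{lemma}

\begin{proof}
The terms with $f_1,f_2$ come from the chain rule, so we may drop them. Apply $\pa_\tau+b\pa_\al$ to $n$, using the variation and the $\al$-derivative of \eqref{kin}. We get
\[
n_\tau+(bn)_\al=e^{2\mu y}\operatorname{div}(e^{-2\mu y}\bv)\,n+e^{-2\mu y}\Im(\dot\bv\,\overline{z_\al})=2\delta n+|D|\vp ,
\]
where $\dot\bv$ is the variation at fixed $z$. By \eqref{bern} and \eqref{kin}, the variation of $-\hat p$ at fixed $z$ has trace $\vp_\tau+b\vp_\al-\frac12\delta\vp-\dot B$. The normal displacement of the interface is $h=n/J$. It changes the trace of $\hat p$ by $-\fa h$ and the curvature by $-(J^{-1}\pa_\al)^2h-K^2h$. The variation of \eqref{curv} is therefore the second component of \eqref{lineq}.
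\end{proof}

We will use the norm $\|w\|^2=\|n\|_1^2+\|\vp\|_{1/2}^2$ and the forms
\begin{align*}
\omega(w,w')&=\int(\vp n'-n\vp')\,d\al,\\
Q(w,w')&=\omega(w,\cA w')=\int\big(\vp|D|\vp'+b(n\vp'_\al+n'\vp_\al)+n\cL n'\big)\,d\al .
\end{align*}
The form $Q$ is symmetric. For this norm it is bounded, and it is a compact perturbation of a coercive form.

\subsection{Short-time existence}

\begin{lemma}\label{lwp}
Smooth symmetric data with embedded boundary give rise to a smooth symmetric solution of (\ref{euler}--\ref{bc}) for a short time.
\end{lemma}

\begin{proof}
For the free boundary Euler equations with positive surface tension in a bounded domain, smooth data give a unique smooth solution for a short time. See \cite{CS1}, and \cite{SZ} for the higher norms. This covers the annular setting: uniqueness preserves the symmetry, and Kelvin's theorem preserves the potential.

In the exterior setting $\delta$ and $g$ are known functions of $\tau$, and we solve \eqref{model} with $c=0$. By the Nash--Moser theorem \cite{Ham}, a smooth tame map whose derivative has a smooth tame family of inverses is locally invertible. We apply this to the map $u\mapsto(u_\tau-\cF(u),u|_{\tau=0})$ on smooth paths.

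We need tame estimates for \eqref{lineq}. The operator $D\cT[f_1]\cT^{-1}$ has order zero and its first component does not involve $\vp$, so it is bounded on $H^{j+1}\times H^{j+1/2}$. Put $a=J^{-3}$ and $(n_j,\vp_j)=J^{-j}\pa_\al^j(n,\vp)$. Up to the source and terms of order zero for $\|\cdot\|$,
\[
(\pa_\tau+b\pa_\al)n_j=|D|\vp_j-\frac{ja_\al}{3a}H\vp_j,\qquad
(\pa_\tau+b\pa_\al)\vp_j=\pa_\al(a\pa_\al n_j)+\frac{ja_\al}3\pa_\al n_j .
\]
In the time derivative of $\int\big(a(\pa_\al n_j)^2+\vp_j|D|\vp_j\big)d\al$ the first terms on the right cancel, and so do the second ones up to $O(\|(n_j,\vp_j)\|^2)$. The transport terms contribute $O(\|(n_j,\vp_j)\|^2)$. With Moser's product estimates we obtain tame bounds for every $j$, hence unique solvability, and the equation bounds the time derivatives.

Now choose a path with the given initial value whose Taylor series at $\tau=0$ solves the equation. Its residual is a $C^\infty$ limit of functions that vanish near $\tau=0$. Local invertibility gives a solution on a short interval.
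\end{proof}

\section{Geometry and nondegeneracy of the Crapper waves}

In this section $\mu=\delta=g=0$ and $0\le A\le1/2$. We collect the facts about \eqref{crapper} that we need. The absence of secondary bifurcations, which is the content of Lemma \ref{ker}, is due to Okamoto--Sh\=oji; see \cite{OS}. We include a proof in our variables.

Write $z_\al=e^{\sigma+i\theta}$, so that $\sigma$ has mean zero and $\theta_\al=-|D|\sigma$. For a steady solution, \eqref{kin} says that $\Psi=cHy$. Then $\bv=-c/\overline{z_\al}$, and (\ref{bern}--\ref{curv}) become
\begin{equation}\label{steady}
|D|\sigma=(B+\tfrac12c^2)e^{\sigma}-\tfrac12c^2e^{-\sigma}.
\end{equation}
For \eqref{crapper}, with $\Lambda=|1-A^2\zeta^2|^2=(1+A^2)^2-4A^2\cos^2\al$, we compute
\begin{equation}\label{formulas}
\begin{gathered}
\sigma_\al=\frac{4A(1+A^2)\sin\al}\Lambda,\qquad \theta_\al=\frac{4A(1-A^2)\cos\al}\Lambda,\\
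\sinh\sigma=-\frac{4A(1+A^2)\cos\al}\Lambda,\qquad c_A^2\cosh\sigma=\frac{2(1-A^4)}\Lambda-c_A^2 .
\end{gathered}
\end{equation}
So \eqref{steady} holds with $c=c_A$ and $B=0$. We call this state $U_A$, and write $\cA_A$, $Q_A$ for the corresponding $\cA$, $Q$. Since $U_0=0$, the vectors
\[
e_1=\cT(U_A)\,\pa_\al U_A/A,\qquad e_2=\cT(U_A)\,\pa_AU_A
\]
are smooth in $A\in[0,1/2]$. The variation of $\int y\Psi_\al\,d\al$ in a direction $\dot u$ is $\omega(\cT u_\al,\cT\dot u)$. At $U_A$ this integral equals $c_A\int y|D|y\,d\al=16\pi c_A\sum_{j\ge1} jA^{2j}=P(A)$. Using also translation invariance, we get
\begin{equation}\label{e12}
\cA_Ae_1=0,\qquad \omega(e_1,e_2)=P'(A)/A>0\qquad(0\le A\le1/2).
\end{equation}

\begin{lemma}\label{geom}
There is $A_*\in(0,1/2)$ with the following properties. The curve $z_A=x+iy$ is embedded for $A<A_*$, and crosses itself transversally for $A_*<A\le1/2$. For $A=A_*$ its only multiple point, up to periods, is $z(\al_*)=z(-\al_*)$ for some $\al_*\in(0,\pi)$. At $\al_*$ we have $x=x_\al=0$, $x_{\al\al}>0$, $y_\al>0$ and $\pa_Ax<0$.
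\end{lemma}

\begin{proof}
We have
\[
x=\al-\frac{4A\sin\al}{1+2A\cos\al+A^2},\qquad \theta=2\arctan\frac{2A\sin\al}{1-A^2}.
\]
Thus $x$ is odd, $y$ is even, and on $(0,\pi)$ we have $y_\al>0$, $|x|<\pi$ and $\pa_Ax<0$. Multiple points therefore correspond to zeros of $x$ in $(0,\pi)$. There are none for $A=0$, while $x(\pi/2)=\pi/2-8/5<0$ for $A=1/2$. Moreover $x_\al<0$ exactly where $2A\sin\al>1-A^2$. So if $x$ has a zero in $(0,\pi)$, its only critical points there are a positive maximum and a minimum beyond $\pi/2$, at which $x_{\al\al}=-e^\sigma\theta_\al>0$. We take for $A_*$ the value at which this minimum is zero.
\end{proof}

\begin{lemma}\label{ker}
If $\|w\|<\infty$ and $\cA_Aw\in\R e_1$, then $w\in\operatorname{span}(e_1,e_2)$.
\end{lemma}

\begin{proof}
By ellipticity $w$ is smooth. For $A=0$ we have $\cA_0w=(|D|\vp+n_\al,\vp_\al+n_{\al\al})$. On the $j$-th Fourier mode this has the distinct eigenvalues $i(j\pm|j|^{3/2})$. So $\ker\cA_0^2=\ker\cA_0$, and this space is spanned by $e_1=4(\sin\al,-\cos\al)$ and $e_2=-4(\cos\al,\sin\al)$.

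Let $A>0$ and $\cM=|D|-c_A^2\cosh\sigma$. From $|D|\sigma=c_A^2\sinh\sigma$ we get
\begin{equation}\label{Mid}
\cM\sigma_\al=0,\qquad \cM\pa_A\sigma=(c_A^2)'\sinh\sigma,\qquad \cM1=-c_A^2\cosh\sigma ,
\end{equation}
and $(c_A^2)'\neq0$. We claim that $\ker\cM=\R\sigma_\al$.

The Blaschke product $\fb=(\zeta^2-A^2)/(1-A^2\zeta^2)$ satisfies $\zeta\fb'/\fb=2(1-A^4)/\Lambda$ on the circle. By \eqref{formulas}, for $j\ge0$ the function $\fb\zeta^j$ and its conjugate are eigenfunctions of $\cM$ with eigenvalue $j+c_A^2>0$. A function $f$ is orthogonal to all of them exactly when $\fb f$ lies in the Hardy space of the disc, vanishes at $0$, and is orthogonal to every $\fb^2\zeta^j$. This means that $\fb f=\zeta p_2(\zeta)/(1-A^2\zeta^2)^2$ with $\deg p_2\le2$. So the orthogonal complement is spanned by
\[
1/\Lambda,\qquad \cos\al/\Lambda,\qquad \sin\al/\Lambda .
\]
These functions have different parities under $\al\mapsto-\al$ and $\al\mapsto\al+\pi$, so each is an eigenfunction. The first is not orthogonal to $\cosh\sigma$, and the second is a multiple of $\sinh\sigma$. Both $\cosh\sigma$ and $\sinh\sigma$ are in the range of $\cM$ by \eqref{Mid}, so these two eigenvalues are not zero. The third function is a multiple of $\sigma_\al$, and the claim follows.

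Now $\dot u=\cT^{-1}w$ solves the linearized steady equations for some variations $\dot c$, $\dot B$. By \eqref{steady}, $\cM\dot\sigma$ is a combination of $\sinh\sigma$ and $\cosh\sigma$. By \eqref{Mid} and the claim, $\dot\sigma$ is a combination of $\sigma_\al$, $\pa_A\sigma$ and $1$. The constant is absent because $\dot\sigma$ has mean zero. After subtracting a combination of $e_1$ and $e_2$ from $w$, we have $\dot\sigma=0$. Then $\dot y=0$, equation \eqref{steady} gives $\dot c=0$, and $\Psi=cHy$ gives $\dot\Psi=0$.
\end{proof}

Let $E_A=\{w:\omega(e_1,w)=\omega(e_2,w)=0\}$. By \eqref{e12}, it is a complement of $\operatorname{span}(e_1,e_2)$.

\begin{lemma}\label{coer}
There is a constant $C_*$ such that, for $0\le A\le1/2$,
\[
Q_A(w,w)+C_*\,\omega(e_1,w)^2\ge\|w\|^2/C_*\qquad\text{whenever }\omega(e_2,w)=0 .
\]
\end{lemma}

\begin{proof}
Such a $w$ lies in $\R e_2\oplus E_A$, and $\omega(e_1,w)$ controls its first component. So it suffices to show that $Q_A$ is coercive on $E_A$; uniformity follows by continuity. For $A=0$,
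\[
Q_0(w,w)=\big\||D|^{1/2}(\vp-Hn)\big\|_0^2+\int n(|D|^2-|D|)n\,d\al ,
\]
which is nonnegative and vanishes only on $\operatorname{span}(e_1,e_2)$. Suppose that coercivity first fails at some $A>0$. Then $Q_A\ge0$ on $E_A$, and by compactness it has a null vector $w\ne0$ there. The functional $Q_A(\cdot,w)$ vanishes on $E_A\oplus\R e_1$, which is the kernel of $\omega(\cdot,e_1)$. Hence $\cA_Aw\in\R e_1$, and Lemma \ref{ker} gives a contradiction.
\end{proof}

\section{Construction of the approximate solution}

We look for $u=U(A,\xi)$ with $A_\tau=\lambda(A,\xi)A$. In this section the components of $\xi$ are independent variables, $\sx$ is small, and $(\rho,\ell)$ ranges over a fixed bounded set. By \eqref{model} and \eqref{xi}, the error is
\[
\cR=\cF(U;\mu,\delta,G)+cU_\al-\lambda A\,\pa_AU-V(G,\xi)\cdot\pa_\xi U,\qquad G=G(U,\xi).
\]

\begin{proposition}\label{approx}
There are formal power series $U/A$, $c$, $\lambda$ in $(\mu,\delta,\gamma)$, with constant terms $U_A/A$, $c_A$, $0$, for which $\cR=0$. Their coefficients are smooth in $A\in[0,1/2]$, $\rho$, $\ell$ and $\al$. The series truncated at degree $N\ge2$ satisfy
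\begin{equation}\label{lambda}
\|\cR\|_s\le C_{N,s}\,A\sx^{N}\quad\text{for all }s,\qquad
\lambda=\delta\Big(\frac{5P(A)}{2AP'(A)}+O(\sx)\Big).
\end{equation}
\end{proposition}

\begin{proof}
Consider the map
\begin{equation}\label{iso}
(w,a_1,a_2)\mapsto\cA_Aw+a_1e_1-a_2e_2
\end{equation}
from $\big(E_A\cap(H^{s+2}\times H^{s+3/2})\big)\times\R^2$ to the mean zero pairs in $H^{s+1/2}\times H^s$. The operator $\cA_A$ is a compact perturbation of the isomorphism $w\mapsto(|D|\vp,(J^{-3}n_\al)_\al)$, so \eqref{iso} has index zero. If $(w,a_1,a_2)$ is in its kernel, applying $\omega(e_1,\cdot)$ and \eqref{e12} gives $a_2=0$. Then $w=0$ by Lemma \ref{ker}, and so $a_1=0$. Thus \eqref{iso} is invertible for every $s$, smoothly in $A\in[0,1/2]$.

Let $U_j,c_j,\lambda_j$ be the homogeneous parts of degree $j\ge1$. The series $G$ has no constant term, so $V(G,\xi)\cdot\pa_\xi$ raises degrees by at least one. The part of degree $j$ of $\cT(U_A)\cR/A$ is therefore the image under \eqref{iso} of $(\cT(U_A)U_j/A,c_j,\lambda_j)$, plus terms determined by lower degrees. Those terms are smooth at $A=0$, because $\cF(0)=0$ and $U$ vanishes at $A=0$. By induction there is exactly one formal solution with $\cT(U_A)U_j\in E_A$ for all $j\ge1$. Taylor's theorem applied to $\cR/A$ gives the bound on $\cR$.

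Let $u^\star(\al)=(\Pi y(-\al),-\Psi(-\al))$. Equations (\ref{kin}--\ref{curv}) are reversible:
\[
\cF(u^\star;\mu,-\delta,g)=-\cF(u;\mu,\delta,g)^\star,\qquad \cB(u^\star;\mu,-\delta,g)=\cB(u;\mu,\delta,g).
\]
This reflection preserves $U_A$ and $E_A$, and the operator $V(g,\xi)\cdot\pa_\xi$ changes sign under $\delta\mapsto-\delta$. Hence $(U^\star,c,-\lambda)$, evaluated at $-\delta$, is another formal solution with the same normalization. By uniqueness, $\lambda$ is odd in $\delta$.

It remains to find the coefficient $\lambda_\delta$ of $\delta$ in $\lambda$. At $\mu=\delta=g=0$, equations \eqref{kin} and \eqref{bern} give $\cT\pa_\delta\cF=\big(2yx_\al,\Pi(\frac12\Psi-2y\psi_y)\big)$. Applying $\omega(Ae_1,\cdot)$ to the coefficient of $\delta$ in $\cT(U_A)\cR$, we get
\[
\lambda_\delta AP'(A)=\int\Big(2y(\psi_xx_\al+\psi_yy_\al)-\tfrac12\Psi y_\al\Big)d\al=\tfrac52P(A).\qedhere
\]
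\end{proof}

\section{Proof of existence up to the splash}

\subsection{Definition of the solution and a priori estimates}

Assume the hypotheses of Theorem \ref{main3}. Put $\nu=2-\kappa$ in case (a), $\nu=1$ in case (b), and $R_*=m^{-\kappa}$. Let $M$ be a large number, and truncate the series of Proposition \ref{approx} at a degree $N$ with $\nu N/2\ge2M+1$.

From now on, $m$ is large depending on $M$. \emph{Constants, including those in exponents, do not depend on $M$, $N$ or $m$.} This is legitimate because the coefficients of the series do not depend on $N$, and for large $m$ the terms of degree above two have a vanishing effect on the bounds we use. We say that a quantity is \emph{tempered} if it is at most $m^C$, and \emph{negligible} if it is smaller than any power of $m$.

We take the initial data
\[
R=R_0,\quad \tilde R=\tilde R_0,\quad q=q_1,\quad \vartheta=0,\qquad A=m^{-5\kappa/4},\qquad u=U(A,\xi),\qquad\tilde u=0 .
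\]
By Lemma \ref{lwp} there is a smooth symmetric solution with embedded boundary on a maximal interval $[0,T)$. It determines $\xi(\tau)$. We define $A$ and $\vartheta$ by
\[
A_\tau=\lambda(A,\xi)A,\qquad\vartheta_\tau=c(A,\xi),
\]
and we set
\[
u_a=U(A,\xi),\qquad g_a=G(u_a,\xi),\qquad r=u-u_a .
\]
Thus the approximate solution is evaluated along the true radial motion. Let $X^d=H^{d+3/2}\times H^{d+1}$.

\begin{proposition}\label{boot}
Let $M$ be large enough. Suppose that on an interval $[0,t_1]\subset[0,T)$ we have
\begin{gather}
A\le\tfrac12,\qquad \sx\le m^{-\nu/2},\qquad q<0,\label{H1}\\
\|r\|_{X^{12}}+\|\tilde u\|_{X^{12}}\le m^{-1},\qquad \|r\|_0+\|\tilde u\|_0\le m^{-M}.\label{H2}
\end{gather}
Then all these inequalities are strict on $[0,t_1]$, and $q\le-m^{-C}$.
\end{proposition}

We assume (\ref{H1}--\ref{H2}) in the next three subsections. These hypotheses imply that $u$ is close to $U_A$, so $|z_\al|$ is bounded above and below. By interpolation,
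\begin{equation}\label{H3}
\|r\|_3+\|\tilde u\|_3\le m^{-3M/4}.
\end{equation}
We write $\varkappa$ for any quantity of the form $m^{C-3M/2}$.

\subsection{Estimates for the radial motion}

Here we show that the two boundaries decouple and that the parameters vary slowly.

\begin{lemma}\label{radial}
Let $\varrho=\delta+\ell(\mu^2+\mu A)$. The following hold.
\begin{enumerate}
\item $R^{5/2}P(A)$ is constant up to a factor $1+o(1)$, and $A\asymp(R_*/R)^{5/4}$. In particular $R\gtrsim R_*$.
\item The system \eqref{model} and its analogue for $\tilde u$ hold up to negligible errors (in $H^1$, for the first equation). The quantities $\tilde\delta,\tilde g$ are tempered, and $g=G(u,\xi)+O(\varkappa)$.
\item $\sx\lesssim m^{-\nu}$ and $q\le-m^{-C}$. In the annular setting $q^2\asymp\ell$. The times $t,\tau,\tilde\tau$ are tempered.
\item $|A_\tau|+|\xi_\tau|\lesssim\varrho$, $\ \int\varrho\,d\tau\lesssim\log m$, and $\int(|\tilde\delta|+|\tilde g|)\,d\tilde\tau\lesssim1$.
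\end{enumerate}
\end{lemma}

\begin{proof}
Since $q<0$, we have $\delta>0$, and $R$, $\rho$, $\ell$ do not increase. By \eqref{lambda},
\[
d\log P(A)=\big(\tfrac52+O(m^{-\nu/2})\big)\,d\log(1/R).
\]
As $A\le1/2$ and $P\asymp A^2$, this gives first $\log(R_0/R)\lesssim\log m$, and then part 1.

Because $\gamma\le1$, the flux $q$ is tempered. By \eqref{H2} and the maximum principle, so are $\phi_1$ and $\tilde\phi_1$. The curves $\Gamma$, $\tilde\Gamma$ lie within a factor $e^{C/m}$ of the circles of radii $R$, $\tilde R$, and $\rho\le R_0/\tilde R_0<1$. All angular frequencies in $\phi_1$ and $\tilde\phi_1$ are nonzero multiples of $m$. Consequently $\tilde\phi_1$ and each of its space derivatives are negligible near $\Gamma$, and the same holds for $\phi_1$ near $\tilde\Gamma$.

The boundary values $-\frac12|v|^2-p$ of the harmonic function $\phi_t$ are now seen to be tempered. Expanding $\phi_t$ in a Fourier series on a round annulus between the curves, we find in the same way that $q_t$ is tempered, and that $\pa_t\tilde\phi_1$ and $\pa_t\phi_1$, with their space derivatives, are negligible near $\Gamma$ and $\tilde\Gamma$ respectively. Hence the coupling errors are negligible, and $g$, $\tilde\delta$, $\tilde g$ are tempered. By \eqref{zero} and \eqref{H3}, $\tilde B=\mu+O(\varkappa)$. Now \eqref{geq} completes the proof of part 2, and it also gives
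\begin{equation}\label{gB}
|g|\lesssim\gamma+\mu\ell,\qquad\text{whence}\qquad|B+\mu|\lesssim A .
\end{equation}

In the annular setting, the time integral of the right side of \eqref{radE} is $O(m\int A\,|dR|)=O(mR_*)=o(1)$, since $\kappa>1$. As $q_1\neq0$ is fixed and $R+\tilde R$ decreases, we get $q^2\asymp\ell$. So $(\log m)^{-1/2}\lesssim|q|\lesssim1$. In the exterior setting $q=q_1$. In all cases $\gamma=q^2/(m^2R)\lesssim m^{-\nu}$ and $\delta=\sqrt{\mu\gamma}$. Moreover
\[
dt=R\,|dR|/|q|,\qquad d\tau=m^{3/2}R^{-1/2}|dR|/|q| ,
\]
and part 3 follows.

The bound on $A_\tau$ and $\xi_\tau$ follows from \eqref{lambda}, \eqref{xi}, \eqref{gB} and $\mu\gamma=\delta^2$. We have $\int\delta\,d\tau=\log(R_0/R)\lesssim\log m$. In the annular setting,
\[
\int(\mu^2+\mu A)\,d\tau\lesssim\sqrt{\log m}\,\big(m^{-1/2}+(mR_*)^{1/2}\big)=o(1).
\]
Finally $\int|\tilde\delta|\,d\tilde\tau=\log(\tilde R_0/\tilde R)\lesssim1$. By \eqref{qt}, $|q_t|\lesssim q^2/R^2+(1+mA)/R$, and so
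\[
\int|\tilde g|\,d\tilde\tau\lesssim m^{-1/2}\int(|q_t|+q^2)\,dt\lesssim m^{-1/2}\log m .\qedhere
\]
\end{proof}

\subsection{Energy estimates for $r$ and $\tilde u$}

Here we show that the linearized flow amplifies errors by at most a fixed power of $m$.

\begin{lemma}\label{low}
We have $\|r\|_0+\|\tilde u\|_0\le m^{C-3M/2}$.
\end{lemma}

\begin{proof}
Below, $\cF$, $\cA$ and $Q$ are evaluated at $(u_a;\mu,\delta,g_a)$ and $c(A,\xi)$, and $\cT$ at $u_a$. By Lemma \ref{radial} and \eqref{H3},
\begin{equation}\label{gga}
g-g_a=D_uG(u_a,\xi)r+O(\varkappa).
\end{equation}
The functional $D\cB(u_a)$ is the mean of an expression built from $\pa_\al$, $H$ and smooth multipliers, so it is bounded on $L^2$. Hence $D_uG(u_a,\xi)$ has norm $O(\mu\ell)$ on $L^2$, and in particular $|g-g_a|\lesssim m^{-M}$. By translation invariance, $D_uG(u_a,\xi)\pa_\al u_a=0$.

By \eqref{xi} and the definition of $\cR$,
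\[
\pa_\tau u_a=\cF+c\pa_\al u_a+f_1,\qquad f_1=-\cR+\big(V(g,\xi)-V(g_a,\xi)\big)\cdot\pa_\xi U .
\]
Thus $\|f_1\|_s\lesssim A(m^{-2M}+|g-g_a|)$ for each fixed $s$. Subtracting this equation from \eqref{model}, and using \eqref{zero} and \eqref{H3}, we get
\begin{equation}\label{req}
r_\tau=(D\cF+c\pa_\al)r+f_2,\qquad\|f_2\|_1\lesssim A|g-g_a|+\varkappa .
\end{equation}
Let $w=\cT r$ and $e=\cT\pa_\al u_a/A$. Lemma \ref{lin}, applied to $r$ and to $\pa_\al u_a$, gives in the norm $\|\cdot\|$
\begin{equation}\label{we}
w_\tau=(\cA+\delta\cD)w+O(A|g-g_a|+\varkappa),\qquad e_\tau=(\cA+\delta\cD-\lambda)e+O(m^{-M}).
\end{equation}
The vectors $e$, $e_2$ and the coefficients of $Q$ are smooth functions of $(A,\xi)$, so their time derivatives are $O(\varrho)$. Since $\varrho\ge\delta\ge m^{-C}$, the second equation in \eqref{we} shows that
\begin{equation}\label{Ae}
\|\cA e\|\lesssim\varrho .
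\end{equation}

We have $e=e_1+O(\sx)$. By \eqref{e12} we can therefore write
\[
w=ae+w',\qquad\omega(e_2,w')=0,\qquad|a|\lesssim m^{-M}.
\]
The component $ae$ does not contribute to \eqref{gga}, so $|g-g_a|\lesssim\mu\ell\|w'\|+\varkappa$. With $a^\circ=a_\tau-\lambda a$, equations \eqref{we} become
\[
w'_\tau=\cA w'-a^\circ e+f,\qquad\|f\|\lesssim\varrho\|w'\|+\varkappa .
\]
Differentiating $\omega(e_2,w')=0$, and using $\omega(e_2,\cA w')=Q(e_2,w')$, we find
\begin{equation}\label{acirc}
|a^\circ|\lesssim\|w'\|+\varkappa .
\end{equation}

Let $\cE=Q(w',w')+C_*\omega(e,w')^2$. By Lemma \ref{coer} and the smallness of $\sx$, we have $\cE\asymp\|w'\|^2$. The terms of $\cE_\tau$ that are not evidently small are handled by
\[
Q(\cA w',w')=\omega(\cA w',\cA w')=0,\qquad \omega(e,e)=0,\qquad
\omega(e,\cA w')=Q(e,w')=\omega(w',\cA e)=O(\varrho\|w'\|),
\]
where we used \eqref{Ae}. Together with \eqref{acirc}, this gives
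\[
\cE_\tau\lesssim\varrho\,\cE+\varkappa\,\cE^{1/2}.
\]
Initially $w=0$. Since $\int\varrho\,d\tau\lesssim\log m$ and $\tau$ is tempered, Gronwall's inequality gives $\|w'\|\le m^C\varkappa$. Then \eqref{acirc} and $|\lambda|\lesssim\delta$ give $|a|\le m^C\varkappa$. This is the bound for $r$.

For the outer boundary we linearize at zero, where $\cT$ is the identity, $b=0$, $J=1$, $K=\mu$ and $\fa=\tilde g$. Writing $\tilde u=(n,\vp)$, we have, up to errors $O(\varkappa)$ in $H^1$,
\[
n_{\tilde\tau}=|D|\vp+2\tilde\delta n,\qquad\vp_{\tilde\tau}=-(|D|^2-\mu^2+\tilde g)n+\tfrac12\tilde\delta\vp .
\]
The energy $\tilde\cE=\int\big(\vp|D|\vp+n(|D|^2-\mu^2)n\big)d\al\asymp\|\tilde u\|^2$ satisfies $\tilde\cE_{\tilde\tau}\lesssim(|\tilde\delta|+|\tilde g|)\tilde\cE+\varkappa\tilde\cE^{1/2}$. Lemma \ref{radial} and Gronwall's inequality finish the proof.
\end{proof}

\subsection{Energy estimates for the highest derivatives}

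Here we gain half a derivative at a polynomial cost. We use the tangent angle and arclength variables of \cite{HLS}, \cite{AM}. The corrections to the energy play the role of the reduction to constant coefficients in \cite{AB}, \cite{BD}; they require no smallness.

\begin{lemma}\label{high}
Let $d\ge12$, $2d\in\mathbb Z$. If $u$ and $\tilde u$ are tempered in $X^d$ on $[0,t_1]$, then they are tempered in $X^{d+1/2}$, with a bound that does not otherwise depend on $t_1$.
\end{lemma}

\begin{proof}
We first take $d$ to be an integer. The argument is the same for both boundary components.

\emph{Step 1: the equations in arclength.} Parametrize the component by $X(s,t)$, with $X_s=L(t)e^{i\chi}$, so that one wavelength corresponds to an interval of length $2\pi$. Both $L$ and $1/L$ are tempered. Use the time $dt'=L^{-3/2}dt$, which is tempered too. The material derivative is $D_{t'}=\pa_{t'}+\beta\pa_s$, and we let the point $s=0$ move so that $\beta$ has mean zero. Put
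\[
l=L_{t'}/L,\qquad S=S_1+iS_2=L^{3/2}\,\pa_sv(X)/X_s ,
\]
and in this proof let $\fa$ be $-L^2$ times the outer normal derivative of $p$. Since $p=-\chi_s/L$, the acceleration on the boundary is $-\nabla p=L^{-2}e^{i\chi}(\chi_{ss}+i\fa)$. Differentiating in $s$ the equations for the position and the velocity of a particle, we obtain
\begin{equation}\label{arc}
S_1=\beta_s+l,\qquad D_{t'}\chi=S_2,\qquad D_{t'}S=(\pa_s+i\chi_s)(\chi_{ss}+i\fa)-S^2+\tfrac32lS .
\end{equation}
By hypothesis, the following norms over a period are tempered:
\begin{equation}\label{temp}
X,\ \al(s)\in H^{d+3/2},\qquad\chi_s\in H^{d-1/2},\qquad v,\beta\in H^d,\qquad S\in H^{d-1},\qquad\nabla\phi_t,\ \fa\in H^{d-3/2}.
\end{equation}
For the last two we use that $\phi_t=-\frac12|v|^2-p$ is tempered in $H^{d-1/2}$ on the boundary, and split it as in \eqref{split}. By \eqref{arc}, the functions $\chi_s,\beta,\beta_s,l,S$ and their $t'$-derivatives are tempered in $H^{d-3}$. We call any polynomial in these five functions and $\bar S$ a \emph{coefficient}.

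\emph{Step 2: holomorphic functions.} Let $P_+$ be the projection onto positive frequencies in $s$. We claim that if $f$ is holomorphic, bounded and symmetric in $\Omega$, with boundary values tempered in $H^1$, then
\begin{equation}\label{hol}
P_+f(X)\ \text{ is tempered in }H^{d+1}.
\end{equation}
Split $f$ as in \eqref{split}. The piece that is holomorphic across our curve is as regular as $X$. The other piece $f_1$ is holomorphic in $\Im\al<0$, so its Hilbert transform in the variable $\al$ is $if_1+\mathrm{const}$. That transform differs from the Hilbert transform in the variable $s$ by
\[
\frac1\pi\int\log\left|\frac{e^{-i\al(s)}-e^{-i\al(s')}}{e^{-is}-e^{-is'}}\right|\pa_{s'}f_1\,ds' .
\]
The quotient is bounded away from zero. It is tempered in $H^{d+1}(\T^2)$, because $e^{-i\al(s)}$ is tempered in $H^{d+3/2}$, and the divided difference of $e^{-ijs}$ is a sum of $|j|$ exponentials of frequency $O(|j|)$, different for different $j$. So the integral is tempered in $H^{d+1}$. As $Hf_1-if_1=-2iP_+f_1+\mathrm{const}$, the claim follows.

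Let $F=\bar v$, a holomorphic function of $Z$. The claim applies to $Z^2F'$ and to $ZF_t$. Put
\[
\Theta=P_+\pa_s^{d+1}\chi,\qquad\Sigma=P_+\pa_s^dS_1,
\]
and write $\equiv$ for equality up to terms tempered in $L^2$. We use throughout that the commutator of $P_+$ with a function in $H^{d-3}$ maps $H^{-2}$ to $L^2$.

We have $\bar S=hf$, with $f=X^2F'(X)$ and $h=L^{3/2}e^{2i\chi}X^{-2}$. By Leibniz's rule, \eqref{temp} and \eqref{hol},
\[
P_+\pa_s^d\bar S\equiv0,\qquad P_+\pa_s^{d+1}\bar S\equiv P_+(f\pa_s^{d+1}h)\equiv2i\bar S\,\Theta .
\]
Also $\chi_{ss}-i\fa=L^2e^{i\chi}(F_t+vF')$ is a combination of $XF_t$ and $X^2F'$ with periodic factors that are tempered in $H^d$. From the inequality $\|P_+(hf)\|_d\lesssim\|h\|_d(\|P_+f\|_d+\|f\|_1)$ we see that $P_+\pa_s^d(\chi_{ss}-i\fa)\equiv0$. On positive frequencies $\pa_s=i|D|$, so these three relations read
\begin{equation}\label{rel}
P_+\pa_s^dS_2\equiv-i\Sigma,\qquad P_+\pa_s^{d+1}S_2\equiv|D|\Sigma-2\bar S\,\Theta,\qquad P_+\pa_s^d\fa\equiv|D|\Theta .
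\end{equation}

\emph{Step 3: the system for the highest derivatives.} Apply $P_+\pa_s^{d+1}$ to the second equation in \eqref{arc}, and $P_+\pa_s^d$ to the real part of the third. By \eqref{temp} and \eqref{rel},
\begin{align*}
\big(D_{t'}+(d+1)\beta_s+2\bar S\big)\Theta&\equiv(|D|-\chi_s)\Sigma,\\
\big(D_{t'}+d\beta_s+2S-\tfrac32l\big)\Sigma&=-(|D|^2+\chi_s|D|)\Theta+(\text{tempered in }H^{-1/2}).
\end{align*}
Let $\Xi=|D|^{-1/2}\Sigma$. Both $\Theta$ and $\Xi$ are tempered in $H^{-1/2}$, so operators of order $-1/2$ applied to them give terms $\equiv0$. In particular $|D|^{-1/2}(\beta\Sigma_s)\equiv\beta\Xi_s-\frac12\beta_s\Xi$. Using $S_1=\beta_s+l$, we get
\begin{align*}
\big(D_{t'}+(d+3)\beta_s+2l-2iS_2\big)\Theta&\equiv(|D|^{3/2}-\chi_s|D|^{1/2})\Xi,\\
\big(D_{t'}+(d+\tfrac32)\beta_s+\tfrac12l+2iS_2\big)\Xi&\equiv-(|D|^{3/2}+\chi_s|D|^{1/2})\Theta .
\end{align*}
Hence $W_\pm=\Theta\pm i\Xi$ satisfy, with a coefficient $f_0$,
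\begin{equation}\label{Wpm}
\big(D_{t'}\pm i|D|^{3/2}+(d+\tfrac94)\beta_s+\tfrac54l\big)W_\pm\equiv\big(\mp i\chi_s|D|^{1/2}+f_0\big)W_\mp .
\end{equation}

\emph{Step 4: the corrected energy.} Let $E=\|W_+\|_0^2+\|W_-\|_0^2$, and write $\simeq$ for equality up to $O(m^C(1+E^{1/2}))$. Every quadratic form of order $-1/2$ or less in $W_\pm$ is $\simeq0$. From \eqref{Wpm},
\begin{equation}\label{Et}
E_{t'}+\tfrac52lE\simeq-(2d+\tfrac72)\sum_\pm\langle\beta_sW_\pm,W_\pm\rangle+\Re\big\langle(f_1|D|^{1/2}+f_2)W_-,W_+\big\rangle ,
\end{equation}
with coefficients $f_1,f_2$.

On positive frequencies, $i[|D|^{3/2},\beta]=\frac32\beta_s|D|^{1/2}$ up to order $-1/2$. The transport term does not raise the order of a quadratic form. So \eqref{Wpm} gives
\[
\frac d{dt'}\Re\langle\beta|D|^{-1/2}W_\pm,W_\pm\rangle\simeq\pm\tfrac32\langle\beta_sW_\pm,W_\pm\rangle+\Re\langle f_\pm W_-,W_+\rangle
\]
with coefficients $f_\pm$. Likewise, for any coefficient $f$ and $j\in\{1,\frac32\}$,
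\[
\frac d{dt'}\langle f|D|^{-j}W_-,W_+\rangle\simeq2i\langle f|D|^{3/2-j}W_-,W_+\rangle .
\]
We use the first identity to cancel the sum in \eqref{Et}, and then the second to cancel all the mixed terms. This produces $E^\sharp\simeq E$ with
\[
\frac d{dt'}\big(L^{5/2}E^\sharp\big)\simeq0 .
\]
The initial energy and the length of the time interval are tempered. Integrating, we get $\sup E\le m^C(1+\sup E^{1/2})$. So $E$ is tempered.

Thus $\chi_s$ is tempered in $H^d$ and, by \eqref{rel}, $S$ is tempered in $H^{d-1/2}$. Since $\theta=\chi-\mu x+\mathrm{const}$ and $z_\al=\exp((H+i)\theta)$, we get $y\in H^{d+2}$. We also get $v\in H^{d+1/2}$, and so $\Psi\in H^{d+3/2}$. All these bounds are tempered, which proves the lemma for integer $d$.

If $d$ is not an integer, we carry out Steps 1--3 with $d-\frac12$ derivatives in place of $d$, keeping the regularity \eqref{temp} and \eqref{hol}. The remainders are then half a derivative smoother, so \eqref{Wpm} holds up to terms tempered in $H^{1/2}$. Applying $|D|^{1/2}$ adds $\frac12$ to the coefficient of $\beta_s$, and Step 4 is unchanged.
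\end{proof}

\subsection{Proof of the main results (Theorems \ref{main1}, \ref{main2} and \ref{main3})}

\begin{proof}[Proof of Proposition \ref{boot}]
Lemma \ref{radial} improves the bounds on $\sx$ and $q$. Lemma \ref{low} improves the $L^2$ bound if $M$ is large. By Lemma \ref{high} with $d=12$, both $r$ and $\tilde u$ are tempered in $X^{25/2}=H^{14}\times H^{27/2}$. Interpolation with the $L^2$ bound gives
\[
\|r\|_{X^{12}}+\|\tilde u\|_{X^{12}}\le m^{C-M/28},
\]
which is less than $1/m$ if $M$ is large. Finally, if $A=1/2$ at some time, then the interface is $C^1$-close to a curve with a transversal crossing, by Lemma \ref{geom}. This is impossible, because $\Gamma(t)$ is embedded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
Fix $M$ as in Proposition \ref{boot}. The inequalities (\ref{H1}--\ref{H2}) are strict at $t=0$, so by continuity they hold on $[0,T)$. Since $(R^2)_t=2q\le-m^{-C}$, the time $T$ is finite.

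Now fix $m$, and apply the argument of Lemma \ref{high} with $d=12,\frac{25}2,13,\dots$, reading ``tempered'' as ``bounded on $[0,T)$''. Every Sobolev norm of $u$ and $\tilde u$ is bounded on $[0,T)$, and the equations bound the time derivatives. So the boundary and the velocity on it are smooth up to $t=T$, and $z_\al\ne0$. The curve $\tilde\Gamma(T)$ is nearly a circle and is far from $\Gamma(T)$. If $\Gamma(T)$ were embedded, Lemma \ref{lwp} would continue the solution. Therefore the solution ends in a splash on $\Gamma$.

In the variables \eqref{change}, the interface is within $O(m^{-\nu})$ of $z_{A}$ in $C^4$. It is embedded for $t<T$ and not for $t=T$. By Lemma \ref{geom}, $A(T)\to A_*$ as $m\to\infty$. Together with \eqref{lambda} and Lemma \ref{radial}, this proves part 3 and $R(T)\asymp m^{-\kappa}$.

By Lemma \ref{geom} again, every multiple point at time $T$ comes, up to periods, from parameters near $\al_*$ and $-\al_*$. For $t$ close to $T$ the two arcs are graphs $x=x_\pm(y,\tau)$ over a fixed short interval. The gap $x_+-x_-$ is uniformly convex there and positive at the endpoints. Its minimum $h(\tau)$ is positive before the splash and zero at the splash. Hence there is exactly one contact per period, and the gap vanishes there exactly to second order.

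To compute $h_\tau$ at the splash, we write
\[
u_\tau=\lambda A\,\pa_AU+\xi_\tau\cdot\pa_\xi U+r_\tau .
\]
By \eqref{req} and \eqref{H3}, $\|r_\tau\|_1=o(\delta)$. The derivatives $\pa_\rho U$ and $\pa_\ell U$ are $O(\sx)$. So \eqref{xi} and \eqref{gB} show that the middle term is $O(\delta\sx+\ell\mu^2)$. This is $o(\delta)$, because $\delta\gtrsim m^{-3/2}(\log m)^{-1/2}$ in the annular setting. Therefore
\[
h_\tau=\delta\Big(\frac{5P(A_*)}{P'(A_*)}\,\pa_Ax(\al_*)+o(1)\Big)<0 ,
\]
and the splash is nondegenerate. This proves part 2.

At $t=0$, the state $u$ is $O(m^{-5\kappa/4})$ in any fixed $C^j$ norm. By \eqref{change}, $\Gamma(0)$ is a polar graph, and $\eta$ and $\phi_1$ vary on the scale $1/m$, with sizes $m^{-1-5\kappa/4}$ and $m^{-1/2-5\kappa/4}$. Thus
\[
\|\eta\|_{C^s}+\|\nabla\phi_1\|_{C^{s-3/2}}\lesssim m^{s-1-5\kappa/4},\qquad\|\nabla\phi_1\|_{L^2}\lesssim m^{-5\kappa/4},
\]
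which is part 1.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main1} and \ref{main2}]
If $s<7/2$, we can choose $\kappa\in(1,2)$ with $5\kappa/4>s-1$. Case (a) of Theorem \ref{main3}, with $q_1=q_0-\varepsilon/2$ and $m$ large, gives Theorem \ref{main1}. For Theorem \ref{main2}, we choose any $\kappa>1$ with $5\kappa/4>s-1$ and use case (b), in which $q_1\to0$ as $m\to\infty$.
\end{proof}

\end{document}
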